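\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm,footskip=1cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{{\rm e}}
\renewcommand{\i}{{\rm i}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\pp}{{\rm pp}}
\newcommand{\as}{{\rm as}}
\newcommand{\Hloc}{H^1_{0,{\rm loc}}}
\newcommand{\bX}{\mathbf X}
\newcommand{\bS}{\mathbf S}
\newcommand{\vA}{\mathcal A}
\newcommand{\vB}{\mathcal B}
\newcommand{\vD}{\mathcal D}
\newcommand{\vE}{\mathcal E}
\newcommand{\vK}{\mathcal K}
\newcommand{\vN}{\mathcal N}
\newcommand{\vO}{\mathcal O}
\newcommand{\vT}{\mathcal T}
\newcommand{\vU}{\mathcal U}
\newcommand{\vW}{\mathcal W}
\DeclarePairedDelimiter\inp\langle\rangle
\newcommand\Step[1]{\par\bigskip\noindent\textit{#1}.\enspace}

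\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\title[Generalized eigenfunctions of $N$-body systems]{Sommerfeld asymptotics and completeness of generalized eigenfunctions for $N$-body Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe at infinity all generalized eigenfunctions in the Besov space $\vB^*$ of a generalized $N$-body Schr\"odinger operator. At every real energy $E$, thresholds included, such a function is a sum of waves. Each wave obeys Sommerfeld's radiation condition with a wave number $k$ for which $E-k^2/2$ is a threshold, and for $k\ne0$ it has a limiting angular distribution. At non-threshold energies the incoming waves determine the outgoing ones through a unitary map. If $E$ is neither a threshold nor an eigenvalue, every such eigenfunction lies in the range of $\delta(H-E)$, which answers a question of Ito and Skibsted. The pair potentials may be singular, may have hard cores, and may decay at any power rate.
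\end{abstract}

\maketitle

\section{Introduction and results}

A system of $N$ charged particles in $\R^d$, $d\geq2$, in the field of fixed nuclei at $R_1,\dots,R_K$ is governed by
\begin{equation}\label{eq:atom}
H=\sum_{j=1}^N\Big(-\frac1{2m_j}\Delta_{x_j}+\sum_{l=1}^K\frac{q_jq^l}{|x_j-R_l|}\Big)+\sum_{1\le i<j\le N}\frac{q_iq_j}{|x_i-x_j|}.
\end{equation}
A nucleus is either a point or a bounded open neighbourhood of $R_l$ whose closure the particles cannot enter. The operator acts on $L^2(\Omega)$ with the Dirichlet condition, $\Omega$ being the set of allowed configurations. We use the norm $|x|^2=\sum m_j|x_j|^2$ and write $\hat x=x/|x|$ and $\partial_r=\hat x\cdot\nabla$. Growth at infinity is measured by
\[
\|u\|_{\vB^*}^2=\sup_{R\geq1}R^{-1}\int_{|x|<R}|u|^2\,\d x,\qquad
\|u\|_{\as}^2=\limsup_{R\to\infty}R^{-1}\int_{|x|<R}|u|^2\,\d x .
\]
The first norm defines the Besov space $\vB^*$, which is the dual of the usual Besov space $\vB$ \cite[Section 14.1]{Ho}. The subspace where $\|u\|_\as=0$ is denoted $\vB^*_0$, and $\|\cdot\|_\as$ is the quotient norm of $\vB^*/\vB_0^*$. Let $\vE_E$ be the space of solutions $\phi\in\vB^*$ of $(H-E)\phi=0$ that obey the Dirichlet condition.

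Ito and Skibsted \cite{IS2} proved the $N$-body Rellich theorem: if $E$ is not a threshold, then $\vE_E\cap\vB_0^*\subset L^2$. Scattering states therefore first appear in $\vB^*$. If $E$ is not an eigenvalue either, the spectral density $\delta(H-E)$ maps $\vB$ into $\vE_E$. They asked whether its range accounts for all of $\vE_E$, and they expected this space to contain the whole of scattering theory. We confirm this, and we determine how an arbitrary element of $\vE_E$ behaves at infinity. For the model \eqref{eq:atom} part of our results can be stated as follows.

\begin{proposition}\label{prop:atom}
Let $H$ be given by \eqref{eq:atom}, $E\in\R$ and $\phi\in\vE_E$.
\begin{enumerate}[(1)]
\item Modulo $\vB_0^*$ we have $\phi=\sum_ku_k$ with $(\partial_r-\i k)u_k\in\vB_0^*$, where $k$ runs over the real numbers for which $E-k^2/2$ is a threshold.
\item If $E$ is neither a threshold nor an eigenvalue, then $\phi=\delta(H-E)f$ for some $f\in\vB$.
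\end{enumerate}
\end{proposition}

For one particle, results of this kind go back to Agmon and H\"ormander \cite{AH}; see \cite[Chapter 14]{Ho} and, for long-range potentials, \cite{GY}. For $N$-body operators, Besov space bounds of the resolvent are due to Jensen and Perry \cite{JP}. Isozaki \cite{Is} found a radiation condition that prescribes the sign of the radial velocity, and both results were extended to hard cores in \cite{AIIS}. Yafaev \cite{Ya1,Ya2} proved radiation estimates for the angular derivatives and studied the eigenfunctions attached to short-range channels. For smooth potentials Vasy \cite{Va1,Va2} obtained microlocal descriptions of generalized eigenfunctions.

The closest work is that of Skibsted \cite{Sk1,Sk2,Sk3}. For potentials without hard cores that decay faster than $|y|^{1-\sqrt3}$, he constructs channel wave matrices and finds the asymptotics in $\vB^*/\vB_0^*$ of the eigenfunctions in their ranges. His theory is complete at almost every energy \cite{Sk1}. For three particles \cite{Sk2} and for short-range potentials \cite{Sk3} it is complete at every energy that is neither a threshold nor an eigenvalue.

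We go beyond these results in three ways. First, we treat every element of $\vE_E$, however it was produced. Second, we allow hard cores and every power rate of decay. This includes the systems of \cite{Ya3}, for which asymptotic completeness is false and the usual channels cannot describe the continuous spectrum. Third, our asymptotic theorem holds at thresholds, where no limiting absorption principle is available in general.

The proof shows that the radial momentum and the functions of $\hat x$ act as commuting normal operators on a Hilbert space of waves at infinity. This is a fixed energy counterpart of Derezi\'nski's asymptotic velocity \cite{De,DG}. The convex functions we use, and the idea of commuting with them, are Yafaev's \cite{Ya1}. The wave numbers are identified by the conjugation argument of Froese and Herbst \cite{FH}, used here with an imaginary exponent.

\subsection{Generalized $N$-body models}

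We work in the setting of \cite{IS1,IS2}, which contains \eqref{eq:atom}. Let $\bX$ be a Euclidean space with unit sphere $\bS$. Let $\{\bX_a\}_{a\in\vA}$ be a finite family of subspaces that is stable under intersection and contains $\bX_{a_{\min}}=\bX$ and $\bX_{a_{\max}}=\{0\}$. Put $\bX^a=\bX_a^\perp$, split $x=x^a+x_a$ accordingly, and write $b\subset a$ if $\bX^b\subset\bX^a$. For each $b\neq a_{\min}$ we are given an open set $\Omega_b\subset\bX^b$ with compact complement and a real potential $V_b$ on $\Omega_b$. The following condition is in force throughout.

\begin{cond}\label{cond}
For some $\varepsilon\in(0,1]$ each $V_b$ is a sum $V_b^{(1)}+V_b^{(2)}$ of real functions such that:
\begin{enumerate}[(1)]
\item $V_b^{(1)}\in C^\infty(\overline{\Omega_b})$ and $\partial^\alpha V_b^{(1)}(y)=O(|y|^{-\varepsilon-|\alpha|})$ for all $\alpha$;
\item $V_b^{(2)}$ has bounded support and is compact from $H^1_0(\Omega_b)$ to its dual.
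\end{enumerate}
\end{cond}

Let $\Omega^a$ be the set of $x\in\bX^a$ with $x^b\in\Omega_b$ whenever $a_{\min}\ne b\subset a$. The operator
\[
H^a=\tfrac12(p^a)^2+\sum_{a_{\min}\neq b\subset a}V_b(x^b),\qquad p=-\i\nabla,
\]
is defined on $L^2(\Omega^a)$ by its form on $H^1_0(\Omega^a)$, and $H^{a_{\min}}=0$ on $\C$. For $a=a_{\max}$ we write $H$ and $\Omega$. The set of thresholds is $\vT=\bigcup_{a\neq a_{\max}}\sigma_\pp(H^a)$.

We write $u\in\Hloc$ if $\chi u\in H^1_0(\Omega)$ for all $\chi\in C^\infty_{\rm c}(\bX)$. Thus
\[
\vE_E=\{\phi\in\vB^*\cap\Hloc\mid(H-E)\phi=0\}.
\]
The norm of $L^2_s=\inp{x}^{-s}L^2(\Omega)$ is $\|\cdot\|_s$. Inner products are linear in the second entry, and $\inp{T}_w=\inp{w,Tw}$.

We quote two results. The first is proved in \cite{IS1} with the vector field of Graf \cite{Gr}; see also \cite[Sections 1.1 and 2]{IS2}.

\begin{lemma}\label{lem:mourre}
The set $\vT$ is closed and countable. Non-threshold eigenvalues have finite multiplicity and exponentially decaying eigenfunctions. For each $E\notin\vT$ there is a smooth gradient field $\tilde\omega$, with Jacobian $\tilde\omega_*$, such that $\tilde\omega-x$, $\tilde\omega_*$ and $\tilde\omega_*x-x$ are bounded and $A=\Re(\tilde\omega\cdot p)$ has the following properties.

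The form $\i[H,A]$ equals $p\cdot\tilde\omega_*p$ plus a bounded function. There are constants $\sigma,C>0$ and a compact operator $K$ such that, for all $w\in\vD(H)$ of bounded support,
\begin{equation}\label{eq:mourre}
-2\,\Im\inp{Hw,Aw}=\inp{\i[H,A]}_w\geq\sigma\|w\|^2-C\|(H-E)w\|^2-\inp{K}_w .
\end{equation}
\end{lemma}

The Mourre estimate is normally stated with a cutoff $\varphi(H)$, where $\varphi=1$ near $E$. It takes the form \eqref{eq:mourre} because $\|(1-\varphi(H))w\|_{H^1}\le C\|(H-E)w\|$.

The second result is from \cite[Section 1.2]{AIIS}. Let $R(z)=(H-z)^{-1}$.

\begin{lemma}\label{lem:lap}
Let $E\in\R\setminus(\vT\cup\sigma_\pp(H))$.
\begin{enumerate}[(1)]
\item For non-real $z$ near $E$ the operators $R(z)$ and $pR(z)$ are uniformly bounded from $\vB$ to $\vB^*$. They have boundary values at $E\pm\i0$ in the norm of operators $L^2_s\to L^2_{-s}$, $s>1/2$, and these are bounded from $\vB$ to $\vB^*$. For $f\in\vB$ the function $u=R(E\pm\i0)f$ is in $\Hloc$ and solves $(H-E)u=f$.
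\item There are $\gamma>0$ and a self-adjoint operator $B=\Re(\omega\cdot p)$, with $\omega-\hat x$ and ${\rm div}\,\omega$ of size $O(|x|^{-1})$, with the following property. If $F'\in C_{\rm c}^\infty(\R)$ and ${\rm supp}\,F\subset(-\infty,\gamma)$, then $F(\pm B)$ is bounded on every $L^2_s$ and $F(\pm B)R(E\pm\i0)\vB\subset\vB_0^*$.
\item Let $u\in\vB_0^*\cap\Hloc$ solve $(H-E)u=0$ outside a bounded set, and put $\alpha_0=\sup\{\alpha\geq0\mid\e^{\alpha|x|}u\in\vB_0^*\}$. Then either $E+\alpha_0^2/2\in\vT$ or $u$ has bounded support.
\end{enumerate}
\end{lemma}

For such $E$ we put $\delta(H-E)=(2\pi\i)^{-1}\big(R(E+\i0)-R(E-\i0)\big)$.

\subsection{Generalized eigenfunctions in the general framework}

Fix $E\in\R$. A \emph{$k$-wave}, for $k\in\R$, is a function $u\in\vB^*\cap\Hloc$ with
\[
(H-E)u\in\vB_0^*\quad\text{and}\quad(\partial_r-\i k)u\in\vB_0^* .
\]
The set $\Lambda_E=\{k\in\R\mid E-k^2/2\in\vT\}$ is compact and countable. Our first main result puts no restriction on $E$.

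\begin{thm}\label{thm:waves}
Let $\phi\in\vB^*\cap\Hloc$ and suppose that $f=(H-E)\phi\in\vB$.
\begin{enumerate}[(1)]
\item There are $k$-waves $u_k$, $k\in\Lambda_E$, unique modulo $\vB_0^*$, such that
\[
\phi=\sum_{k\in\Lambda_E}u_k\quad\text{with convergence in }\vB^*/\vB_0^* .
\]
\item The wave $u_k$ lives on those planes $\bX_a$, $a\neq a_{\max}$, for which $E-k^2/2$ is an eigenvalue of $H^a$. That is, $g(\hat x)u_k\in\vB_0^*$ for every $g\in C(\bS)$ that vanishes on these planes.
\item For $k\ne0$ there is a finite measure $\mu_k$ on $\bS$ such that
\[
\lim_{R\to\infty}R^{-1}\int_{|x|<R}g(\hat x)|u_k|^2\,\d x=\int g\,\d\mu_k,\qquad g\in C(\bS).
\]
Moreover $\sum_{k\ne0}\mu_k(\bS)<\infty$, and
\begin{equation}\label{eq:balance}
\sum_{k\neq0}k\,\mu_k(\bS)=2\,\Im\inp{f,\phi}.
\end{equation}
\item If $E\notin\vT$, then $R^{-1}\int_{|x|<R}g(\hat x)|\phi|^2\,\d x\to\sum_k\int g\,\d\mu_k$ for all $g\in C(\bS)$.
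\end{enumerate}
\end{thm}

Now let $E\notin\vT$, so that $0\notin\Lambda_E$. We call $\phi^\pm=\sum_{\pm k>0}u_k\in\vB^*/\vB_0^*$ the \emph{outgoing} and \emph{incoming parts} of $\phi$. Their \emph{flux} is $\sum_{\pm k>0}|k|\mu_k(\bS)$. Put
\[
\vK^\pm=\{\phi^\pm\mid\phi\in\vE_E\},
\]
and let $P$ be the projection onto the $L^2$-eigenspace $\ker(H-E)$, which may be trivial. Our second main result classifies the generalized eigenfunctions.

\begin{thm}\label{thm:complete}
Let $E\in\R\setminus\vT$.
\begin{enumerate}[(1)]
\item If $E$ is not an eigenvalue, then $\delta(H-E)\vB=\vE_E$.
\item The spaces $\vK^\pm$ are Hilbert spaces with the flux as squared norm. The maps $\phi\mapsto\phi^\pm$ are Banach space isomorphisms of $(1-P)\vE_E$ onto $\vK^\pm$, and
\[
S(E):\vK^-\to\vK^+,\qquad\phi^-\mapsto\phi^+,
\]
is unitary.
\item Let $u_k$, $\pm k>0$, be a wave in the decomposition of any function as in Theorem \ref{thm:waves}, and let $g\in C(\bS)$. Then $g(\hat x)u_k\in\vK^\pm$. Thus $\vK^\pm$ is the orthogonal sum of its subspaces of $k$-waves, and each of these carries a projection-valued measure on $\bS$.
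\end{enumerate}
\end{thm}

Proposition \ref{prop:atom} is contained in these theorems. The operator $S(E)$ is a scattering matrix defined without reference to channels. Its projection-valued measures select speeds and directions, and so yield differential cross sections at each fixed energy. The next result shows that these are the quantities observed in the time evolution.

\begin{corollary}\label{cor:time}
Let $\psi=\varphi(H)\psi_0$, where $\psi_0\in\vB$ and $\varphi\in C_{\rm c}^\infty(\R\setminus(\vT\cup\sigma_\pp(H)))$, and put $\psi_t=\e^{-\i tH}\psi$. Let $\mu_k^E$ be the measures of $2\pi\i\,\delta(H-E)\psi$, taken to be zero for $E\notin{\rm supp}\,\varphi$. If $g\in C(\bS)$, $\eta\in C_{\rm c}^\infty((0,\infty))$ and $\int\eta=1$, then
\[
\lim_{R\to\infty}\frac1R\int_{\pm t>0}\int\eta\Big(\frac{|x|}R\Big)g(\hat x)\,\Im(\bar\psi_t\,\partial_r\psi_t)\,\d x\,\d t
=\frac1{2\pi}\int\sum_{\pm k>0}k\int g\,\d\mu_k^E\,\d E .
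\]
\end{corollary}

The range of $\delta(H-E)$ also generates solutions that grow much faster than those in $\vB^*$.

\begin{corollary}\label{cor:runge}
Let $E\in\R\setminus(\vT\cup\sigma_\pp(H))$, and let $\phi\in\Hloc$ solve $(H-E)\phi=0$. If there are thresholds above $E$, let $\tau_+$ be the smallest one and assume that $\e^{-\alpha|x|}\phi\in L^2$ for some $\alpha<\sqrt{2(\tau_+-E)}$. Otherwise make no assumption on the growth of $\phi$. Then there are $f_n\in\vB$ such that $\delta(H-E)f_n\to\phi$ in $L^2$ on bounded sets.
\end{corollary}

\begin{remarks*}
\begin{enumerate}[(a),leftmargin=*]
\item Suppose that $E$ is stationary complete in the sense of \cite{Sk1}, so that the channel wave matrices satisfy $\sum_\beta\|W^\pm_\beta(E)^*f\|^2=\inp{f,\delta(H-E)f}$. Then Theorem \ref{thm:complete}(1) shows that \emph{every} $\phi\in\vE_E$ has the form $\sum_\beta W_\beta^\pm(E)g_\beta$ with $\sum_\beta\|g_\beta\|^2<\infty$. By \cite{Sk3} this applies to short-range systems at all $E\notin\vT\cup\sigma_\pp(H)$.
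\item The restriction $k\ne0$ in Theorem \ref{thm:waves}(3) is necessary. On the line, $\phi=2+\sin\log\inp{x}$ is a $0$-wave at $E=0$ for $V=\phi''/(2\phi)$, and $R^{-1}\int_{|x|<R}\phi^2$ has no limit.
\item The bound on $\alpha$ in Corollary \ref{cor:runge} is sharp. Take $H=h\otimes1-\frac12\partial_z^2$ on $\R^2$, where $h$ has lowest eigenvalues $\tau_0<E<\tau_1$ with eigenfunctions $\psi_0,\psi_1$. Then $\vE_E$ is two-dimensional and does not contain the solution $\psi_1\otimes\e^{\sqrt{2(\tau_1-E)}z}$.
\item We do not prove that $\mu_k^E$ is continuous in $E$, nor that the waves factor into cluster eigenstates and spherical waves. At thresholds we describe the solutions that exist, but we do not construct any.
\end{enumerate}
\end{remarks*}

\section{Proof of Theorem \ref{thm:waves}}\label{sec:waves}

We first collect some tools. We write $T=\vO(t)$ if $T$ is bounded from $L^2_s$ to $L^2_{s-t}$ for all $s$. Operators of order $\vO(0)$ are bounded on $\vB$, $\vB^*$ and $\vB_0^*$, see \cite[Theorem 14.1.4]{Ho}. Recall that for $s>1/2$
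\[
L^2_s\subset\vB\subset L^2_{1/2}\subset L^2_{-1/2}\subset\vB_0^*\subset\vB^*\subset L^2_{-s}.
\]
For a function $\eta$ on $[0,\infty)$ we put $\eta_R(x)=\eta(|x|/R)$. We fix a real $\chi\in C_{\rm c}^\infty([0,\infty))$ that equals one near zero.

Choose $\lambda>0$ with $H-E+\lambda\geq1$, and set
\[
G=\lambda(H-E+\lambda)^{-1},\qquad L=(H-E)G=\lambda(1-G).
\]
Commutation with the weights shows that $G$, $pG$ and $pGp$ are $\vO(0)$. If $u\in\vB^*\cap\Hloc$ and $f=(H-E)u\in\vB^*$, then
\begin{equation}\label{eq:G}
u=Gu+\lambda^{-1}Gf\quad\text{and}\quad Lu=Gf.
\end{equation}
Conversely, for any $u\in\vB^*$ we have $Gu\in\Hloc$ and $(H-E)Gu=Lu$. In particular $\vE_E$ is the kernel of $L$ in $\vB^*$.

Next we need functions that respect the collision planes. A smooth homogeneous function $n$ on $\bX\setminus\{0\}$ is \emph{adapted} if, for each $a$, $n(x)=n(x_a)$ near $\bX_a\setminus\{0\}$. A smooth vector field $Y$, homogeneous of degree zero, is \emph{adapted} if $Y(x)=Y(x_a)\in\bX_a$ there. It is \emph{tangential} if it is adapted and $Y\cdot x=0$. We denote the Hessian of $n$ by $n''$. The following lemma is proved in Appendix \ref{app}.

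\begin{lemma}\label{lem:adapted}
\leavevmode
\begin{enumerate}[(1)]
\item For small $\kappa>0$ there is a convex adapted function $m_\kappa$ of degree one with $|x|\le m_\kappa\le(1+3\kappa)|x|$ and $|\nabla m_\kappa-\hat x|\le3\sqrt\kappa$.
\item For finitely many tangential fields $Y_j$ there is an adapted function $m$ of degree one with $\sum_jY_j\otimes Y_j\le|x|m''$.
\item For every adapted function $n$ of degree one we have $|x|n''=\sum_{i,j}c_{ij}Y_i\otimes Y_j$, with finitely many tangential fields $Y_j$ and bounded functions $c_{ij}$.
\end{enumerate}
\end{lemma}

For $g\in C^\infty(\bX)$ the functions $g(\nabla m_\kappa)$ and $m_\kappa g(\nabla m_\kappa)$ are adapted. Hence the adapted functions of degree zero, and also those of degree one, are dense in $C(\bS)$. For the same reason each point of $\bS$ has adapted cutoff functions of arbitrarily small conic support.

Let $Y$ be an adapted field. We tacitly multiply it by a smooth function that vanishes on a large ball and equals one near infinity. If the ball is large enough, then $Y^b(x)=0$ whenever $x^b$ lies in a fixed ball containing $\bX^b\setminus\Omega_b$ and ${\rm supp}\,V_b^{(2)}$. The flow of $Y$ thus preserves $\Omega$ and each $V_b^{(2)}$. Also $Y\cdot\nabla V_b^{(1)}=O(\inp{x}^{-1-\varepsilon})$, since $Y^b=0$ in a conic neighbourhood of $\bX_b$.

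The operator $M_Y=\Re(Y\cdot p)$ generates the unitary group of this flow. Differentiating the form of $H$ along the group, as in \cite[Appendix A]{IS1}, we get
\begin{equation}\label{eq:HM}
\i[H,M_Y]=p\cdot Y_*p+O(\inp{x}^{-1-\varepsilon}),\qquad \i[L,M_Y]=G\,\i[H,M_Y]\,G .
\end{equation}
Here $Y_*=O(\inp{x}^{-1})$ is the symmetrized Jacobian, and the remainder is a function. So $[G,M_Y]=\vO(-1)$. We introduce the bounded self-adjoint operator $T_Y=GM_YG=\vO(0)$. For adapted fields $Y,Y'$, an adapted function $n$ of degree one and a symbol $g$ of order zero,
\begin{subequations}
\begin{align}
&T_Y=Y\cdot pG^2+\vO(-1),\label{eq:Ta}\\
&[T_Y,G],\ [T_Y,T_{Y'}],\ [T_Y,g],\ [G,g],\ [pG,g]=\vO(-1),\label{eq:Tb}\\
&\i[L,T_{\nabla n}]=(pG^2)^*n''pG^2+\vO(-1-\varepsilon),\label{eq:Tc}
\end{align}
\end{subequations}
where $n''$ is cut off near the origin. For the second commutator in \eqref{eq:Tb}, write $T_YT_{Y'}=(M_YG^2)^*M_{Y'}G^2+\vO(-1)$ and note that $[M_Y,M_{Y'}]$ is a first order operator with coefficients $O(\inp{x}^{-1})$. The other statements are immediate from \eqref{eq:HM} and the resolvent identity.

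The bounds in \eqref{eq:Tb} are uniform for $g=\chi_R$, $R\geq 1$. Since $\nabla\chi_R$ is of size $R^{-1}$ and is supported where $|x|\sim R$, we also have, uniformly in $R\geq1$,
\begin{equation}\label{eq:chi}
\|[L,\chi_R]u\|_{\vB}\le C\|u\|_{\vB^*},\qquad\|[T_Y,\chi_R]u\|_{-1/2}\le CR^{-1/2}\|u\|_{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:waves}]
Let $\vU$ be the space of all $u\in\vB^*$ for which
\begin{equation}\label{eq:U}
Lu=f+\sum_{j=1}^JT_{Y_j}h_j
\end{equation}
with some $f\in\vB$, tangential fields $Y_j$ and $h_j\in L^2_{1/2}$. By \eqref{eq:G} the function $\phi$ of the theorem belongs to $\vU$. We admit the sources $T_{Y_j}h_j$ because they make $\vU$ stable under the operators $T_{\nabla n}$.

\Step{Step I} We show that for $u$ as in \eqref{eq:U} and every tangential field $Y_0$,
\begin{equation}\label{eq:rad}
\|T_{Y_0}u\|_{-1/2}\le C\Big(\|u\|_{\vB^*}+\|f\|_\vB+\sum_{j\geq1}\|h_j\|_{1/2}\Big),
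\end{equation}
where $C$ depends only on the fields. Call the sum in parentheses $\Sigma$.

Choose $m$ for $Y_0,\dots,Y_J$ by Lemma \ref{lem:adapted}(2), and put $T=T_{\nabla m}$ and $v=\chi_Ru$. By \eqref{eq:Ta} and \eqref{eq:Tc},
\[
\sum_{j\geq0}\|T_{Y_j}v\|_{-1/2}^2\le\inp{\i[L,T]}_v+C\Sigma^2\le2|\inp{Lv,Tv}|+C\Sigma^2 .
\]
We have $Lv=f_R+\sum_{j\geq1}T_{Y_j}\chi_Rh_j$, where
\[
f_R=\chi_Rf+[L,\chi_R]u+\sum_{j\geq1}[\chi_R,T_{Y_j}]h_j .
\]
By \eqref{eq:Tb} and \eqref{eq:chi}, $\|f_R\|_\vB\le C\Sigma$, and so $|\inp{f_R,Tv}|\le C\Sigma^2$. In the remaining terms we commute $T_{Y_j}$ and $T$:
\[
|\inp{T_{Y_j}\chi_Rh_j,Tv}|\le C\|h_j\|_{1/2}\big(\|T_{Y_j}v\|_{-1/2}+\|v\|_{-3/2}\big).
\]
It follows that $\sum_{j\geq0}\|T_{Y_j}v\|^2_{-1/2}\le C\Sigma^2$ uniformly in $R$. Letting $R\to\infty$ gives \eqref{eq:rad}.

As a consequence, for every adapted $n$ of degree one,
\begin{equation}\label{eq:inv}
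T_{\nabla n}\,\vU\subset\vU .
\end{equation}
Indeed, with $T=T_{\nabla n}$,
\[
LTu=Tf+\sum_jT_{Y_j}Th_j+\sum_j[T,T_{Y_j}]h_j+[L,T]u .
\]
The first and third terms are in $\vB$, and the second has the form allowed in \eqref{eq:U}. By \eqref{eq:Ta}, \eqref{eq:Tc} and Lemma \ref{lem:adapted}(3), the last term is, modulo $\vB$, a finite sum of terms $T_Y\,c\,\inp{x}^{-1}T_{Y'}u$ with $Y,Y'$ tangential and $c$ bounded. By \eqref{eq:rad} we have $c\,\inp{x}^{-1}T_{Y'}u\in L^2_{1/2}$. This proves \eqref{eq:inv}.

\Step{Step II} We pass to the quotient $\vB^*/\vB_0^*$ and use the same letter for a function and its class. Let $\vN$ be the closed subspace where $Gu=u$. It contains the classes of $\vU$, because $L\vU\subset L^2_{1/2}$. Let $\vW\subset\vN$ be the closure of the set of these classes.

By \eqref{eq:Tb}, $\vN$ is invariant under each $T_Y$ and under multiplication by $g=g(\hat x)$ for $g\in C(\bS)$. On $\vN$ we have $T_Y=Y\cdot pG$. The radial momentum
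\[
D=\hat x\cdot pG
\]
is therefore the norm limit of $T_{\nabla m_\kappa}$ on $\vN$ as $\kappa\to0$. It is a bounded operator on $\vN$, and it commutes with each $g$. By \eqref{eq:G}, the classes of $k$-waves are exactly the solutions of $Du=ku$ in $\vN$. For such a class $Gu$ is a representative that is a $k$-wave.

By \eqref{eq:rad}, $T_Y=0$ on $\vW$ if $Y$ is tangential. Apply this to $Y=\nabla n-(n/m_\kappa)\nabla m_\kappa$ and let $\kappa\to0$. We find that $T_{\nabla n}=n(\hat x)D$ on $\vW$. By \eqref{eq:inv} and density,
\begin{equation}\label{eq:gD}
gD\,\vW\subset\vW\quad\text{for all }g\in C(\bS).
\end{equation}

We say that a pair $u,v\in\vB^*$ has the \emph{mean} $\inp{u,v}_\as$ if
\[
\lim_{R\to\infty}R^{-1}\inp{u,\eta_Rv}=\inp{u,v}_\as\int\eta\qquad\text{for all }\eta\in C_{\rm c}^\infty((0,\infty)).
\]
We record four elementary facts. The mean depends only on the classes and is bounded by $C\|u\|_\as\|v\|_\as$, so its existence is preserved under limits in $\vB^*/\vB_0^*$. If $\inp{u,u}_\as$ exists, then it equals $\lim R^{-1}\int_{|x|<R}|u|^2=\|u\|^2_\as$. For a fixed $\eta\ne0$, the quantity $\limsup R^{-1}\|\eta_Ru\|^2$ is equivalent to $\|u\|_\as^2$. Finally, integration by parts gives
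\begin{equation}\label{eq:sym}
\inp{Du,\eta_Rv}-\inp{u,\eta_RDv}=o(R)\quad\text{for }u,v\in\vN .
\end{equation}

We claim that $\inp{u,Dv}_\as$ exists for all $u,v\in\vW$. It suffices to take $u,v\in\vU$. Given $\eta$, put $\zeta(t)=\int_t^\infty\eta$. Then $\i[L,\zeta_R]=G\,\i[H,\zeta_R]\,G$ and $\i[H,\zeta_R]=-R^{-1}\eta_R\,\hat x\cdot p+O(R^{-2})$, the remainder being supported where $|x|\sim R$. Hence
\[
R^{-1}\inp{u,\eta_RDv}=\i\inp{\zeta_Ru,Lv}-\i\inp{Lu,\zeta_Rv}+o(1).
\]
Insert \eqref{eq:U}. For $f\in\vB$ we have $\inp{f,\zeta_Rv}\to\zeta(0)\inp{f,v}$. By \eqref{eq:chi} and \eqref{eq:rad} we also have $\inp{T_Yh,\zeta_Rv}\to\zeta(0)\inp{h,T_Yv}$. Since $\zeta(0)=\int\eta$, the claim follows.

If $u,v\in\vB^*\cap\Hloc$ and both $(H-E)u$ and $(H-E)v$ are in $\vB$, the same computation with $H-E$ in place of $L$ gives Green's formula
\begin{equation}\label{eq:green}
\inp{u,Dv}_\as=\i\inp{u,(H-E)v}-\i\inp{(H-E)u,v}.
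\end{equation}

\Step{Step III} Let $\vK$ be the closure of $D\vW$. By \eqref{eq:gD} it is contained in $\vW$. By Step II the mean exists on $\vW\times\vK$. So $\vK$ is a Hilbert space with inner product $\inp{\cdot,\cdot}_\as$ and norm $\|\cdot\|_\as$. By \eqref{eq:sym}, $D$ is a bounded self-adjoint operator on $\vK$.

Let $u\in\vW$. By the Riesz lemma, $u=u_0+u'$ with $u'\in\vK$ and $\inp{v,u_0}_\as=0$ for all $v\in\vK$. Then $\|Du_0\|_\as^2=\inp{D^2u_0,u_0}_\as=0$. Conversely, an element of $\vK$ annihilated by $D$ is orthogonal to $D\vW$, and so it vanishes. Therefore
\begin{equation}\label{eq:split}
\vW=\ker(D|_\vW)\oplus\vK,\qquad D\text{ is injective on }\vK .
\end{equation}
In particular $D\vK$ is dense in $\vK$, and hence so is $D^2\vW$. For $w\in\vW$ we have $gD^2w=D(gDw)\in\vK$ by \eqref{eq:gD}. Thus $g\vK\subset\vK$. Multiplication therefore defines a $*$-representation of $C(\bS)$ on $\vK$ that commutes with $D$.

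\Step{Step IV} We locate the spectrum of $D$. For $a\in\vA$ let $\vT_a$ be the union of the sets $\sigma_\pp(H^b)$ with $b\subset a$ and $b\neq a_{\max}$. Let $g$ be a real adapted function of degree zero whose support misses $\bX_b\setminus\{0\}$ for all $b\not\subset a$. We claim that
\begin{equation}\label{eq:below}
E-k^2/2\notin\vT_a\quad\Longrightarrow\quad\|gu\|_\as\le C\|g(D-k)u\|_\as\ \text{ for all }u\in\vW .
\end{equation}
The case $a=a_{\max}$, $g=1$, in which $\vT_a=\vT$, is included.

Let $H_a$ be obtained from $H$ by removing the potentials and hard cores with $b\not\subset a$. This is again a generalized $N$-body operator. Each of its sub-Hamiltonians is either some $H^b$ with $b\subset a$, or the sum of such an operator and a free Laplacian in further variables. The latter has no eigenvalues. So the threshold set of $H_a$ is $\vT_a$, and we can take $A$ from Lemma \ref{lem:mourre} for $H_a$ at the energy $E'=E-k^2/2$.

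It suffices to prove \eqref{eq:below} for $u\in\vU$. Fix a real $\eta\in C_{\rm c}^\infty((0,\infty))$, $\eta\ne0$, and put $w=\eta_R\,g\,Gu$. Then $\|w\|_{H^1}=O(R^{1/2})$. For large $R$ we have $w\in\vD(H)\cap\vD(H_a)$ and $Hw=H_aw+I_aw$, where $I_a=O(R^{-\varepsilon})$ and $\nabla I_a=O(R^{-1-\varepsilon})$ on the support of $w$.

Recall that $(H-E)Gu=Lu\in L^2_{1/2}$. The field $m_\kappa\nabla g$ is tangential, so $|x|\nabla g\cdot pGu\in\vB_0^*$ by Step II. With errors measured in $L^2$, we obtain
\begin{align*}
(H-E)w&=-\i R^{-1}(\eta')_R\,gDu+o(R^{-1/2}),\\
Aw&=|x|\,\eta_R\,gDu+O(R^{1/2}),\\
\hat x\cdot p\,w&=\eta_R\,gDu+o(R^{1/2}).
\end{align*}
Also $2\,\Im\inp{I_aw,Aw}=\inp{\tilde\omega\cdot\nabla I_a}_w=O(R^{1-\varepsilon})$. The identity in \eqref{eq:mourre} now gives
\[
\inp{\i[H_a,A]}_w=-2\int\frac{|x|}R(\eta\eta')_R\,|gDu|^2\,\d x+o(R).
\]
Since $gDu\in\vK$, the mean $\inp{gDu,gDu}_\as$ exists. Since $-2\int t\,\eta\eta'\,\d t=\int\eta^2\,\d t$, we conclude that
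\begin{equation}\label{eq:virial}
\inp{\i[H_a,A]}_w=\|\hat x\cdot p\,w\|^2+o(R).
\end{equation}

Now put $v=\e^{-\i k|x|}w$. The conjugation replaces $p$ by $p-k\hat x$, and $\tilde\omega_*\hat x=\hat x+O(|x|^{-1})$. Using \eqref{eq:virial} we get
\begin{align*}
\inp{\i[H_a,A]}_v&=\inp{\i[H_a,A]}_w-2k\,\Re\inp{w,\hat x\cdot p\,w}+k^2\|w\|^2+O(1)\\
&=\|(\hat x\cdot p-k)w\|^2+o(R).
\end{align*}
Similarly,
\[
\e^{\i k|x|}(H_a-E')v=(H_a-E)w-k(\hat x\cdot p-k)w+O(R^{-1/2}),
\]
and $\|(H_a-E)w\|=o(R^{1/2})$. Finally $\inp{K}_v=o(R)$, because $R^{-1/2}v$ tends weakly to zero. The Mourre estimate \eqref{eq:mourre} for $H_a$, $E'$ and $v$ therefore yields
\[
\sigma\|w\|^2\le C\|(\hat x\cdot p-k)w\|^2+o(R).
\]
Dividing by $R$ and taking the upper limit gives \eqref{eq:below}.

\Step{Step V} We complete the proof. By \eqref{eq:below} with $g=1$, the spectrum of $D$ on $\vK$ lies in $\Lambda_E$, and $\ker(D|_\vW)=0$ unless $0\in\Lambda_E$. As $\Lambda_E$ is countable, $\vK$ is the orthogonal sum of the eigenspaces of $D$. Together with \eqref{eq:split} this gives the decomposition in (1).

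For uniqueness, suppose that $\sum u_k=0$ for some $k$-waves $u_k$. By \eqref{eq:sym}, $\inp{u_k,u_{k'}}_\as=0$ for $k\neq k'$. Pairing the partial sums with $u_k$ shows that $\inp{u_k,\eta_Ru_k}=o(R)$. Hence $u_k\in\vB_0^*$.

For (2), let $\theta\in\bS$ lie on none of the planes listed there, and let $\bX_a$ be the smallest plane containing $\theta$. Every $b\subset a$ has $\theta\in\bX_b$, so $E-k^2/2\notin\vT_a$. Also $\theta\notin\bX_b$ for $b\not\subset a$. By \eqref{eq:below}, $gu_k=0$ for an adapted cutoff $g$ at $\theta$. Compactness and approximation give (2).

For (3), let $\mu_k$ be the measure that represents the positive functional $g\mapsto\inp{u_k,gu_k}_\as$. If $g\geq0$, then $g^{1/2}u_k\in\vK$, and this gives the stated limit. The sum of the $\mu_k(\bS)$ is the squared norm of the $\vK$-component of $\phi$. Formula \eqref{eq:balance} is \eqref{eq:green} with $u=v=\phi$.

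If $E\notin\vT$, then $\phi\in\vK$. Statement (4) follows because $g^{1/2}$ preserves each eigenspace of $D$.
\end{proof}

\section{Proof of Theorem \ref{thm:complete} and its corollaries}

We keep the notation of Section \ref{sec:waves} and assume that $E\notin\vT$. Then $\vW=\vK=\vK_+\oplus\vK_-$, where $\vK_\pm$ are the positive and negative spectral subspaces of $D$. We write $u^\pm$ for the components of $u\in\vK$. Since $\Lambda_E$ is closed and does not contain zero, the flux form $\pm\inp{u,Dv}_\as$ is an equivalent inner product on $\vK_\pm$.

\begin{proof}[Proof of Theorem \ref{thm:complete}]
We shall show in particular that $\vK^\pm=\vK_\pm$.

\Step{Step I} We construct bounded operators $R_\pm:\vB\to\vB^*$ with
\begin{equation}\label{eq:Rpm}
(H-E)R_\pm=1-P,\qquad PR_\pm=0,\qquad R_\pm f\in\vK_\pm\ \text{ for }f\in\vB .
\end{equation}

Suppose first that $E$ is not an eigenvalue, and take $R_\pm=R(E\pm\i0)$. Only the last property needs a proof, and we give it for $u=R_+f$. Let $v$ be a $k$-wave in $\vK$ with $k<0$, and put $v_R=\eta_Rv$. Then $\|(B-k)v_R\|=o(R^{1/2})$. Take $F$ as in Lemma \ref{lem:lap}(2) with $F=1$ on $(-\infty,0]$, and put $z=(1-F(B))v_R$. The spectral theorem gives $\|z\|=o(R^{1/2})$, while $\|z\|_1=O(R^{3/2})$. Hence
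\[
\|z\|_\vB\le C\|z\|^{1/2}\|z\|_1^{1/2}=o(R).
\]
Since $\|v_R\|_\vB=O(R)$ and $F(B)u\in\vB_0^*$, we get
\[
\inp{v_R,u}=\inp{z,u}+\inp{v_R,F(B)u}=o(R).
\]
So $u$ is orthogonal to $\vK_-$, that is, $u\in\vK_+$.

Now suppose that $E$ is an eigenvalue. Eigenfunctions of $H+t\e^{-x^2}$ at the energy $E$ for different values of $t$ are orthogonal in $L^2(\e^{-x^2}\d x)$. We can therefore choose $U=t\e^{-x^2}$ such that $E\notin\sigma_\pp(H+U)$. The thresholds are unchanged. Let $R'_\pm=(H+U-E\mp\i0)^{-1}$. Then
\[
(H-E)R'_\pm=1-UR'_\pm ,
\]
the operator $UR'_\pm$ is compact on $\vB$, and the argument above shows that $R'_\pm f\in\vK_\pm$.

If $\xi\in\vB^*$ annihilates the range of $1-UR'_\pm$, then $\xi=R'_\mp U\xi$. So $\xi\in\vE_E$ and its class lies in $\vK_\mp$. By \eqref{eq:balance} such a function is in $\vB_0^*$, and by the Rellich theorem \cite{IS2} it is in $\ker(H-E)$. By the Fredholm alternative, $1-UR'_\pm$ has a bounded right inverse $\Gamma_\pm$ on $(1-P)\vB$. The operators $R_\pm=(1-P)R'_\pm\Gamma_\pm(1-P)$ satisfy \eqref{eq:Rpm}.

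In both cases $\inp{R_+f,DR_-f'}_\as=0$. By \eqref{eq:green} this means that $\inp{R_+f,f'}=\inp{f,R_-f'}$ for $f,f'\in\vB$.

\Step{Step II} Let $\phi\in\vE_E$ and $f\in\vB$. Green's formula \eqref{eq:green} gives
\begin{equation}\label{eq:pair}
\inp{R_\pm f,D\phi^\pm}_\as=-\i\inp{f,(1-P)\phi}.
\end{equation}
Taking the supremum over $f$ we obtain
\begin{equation}\label{eq:equiv}
\|\phi^\pm\|_\as\le\|(1-P)\phi\|_{\vB^*}\le C\|\phi^\pm\|_\as .
\end{equation}
So $\vK^\pm$ is a closed subspace of $\vK_\pm$, isomorphic to $(1-P)\vE_E$.

We show that it is dense, for the upper sign. The operators $Z_\pm=R_\pm+\lambda^{-1}(1-P)$ satisfy $LZ_\pm=1-P$, and they are adjoint to each other on $\vB$. For a tangential field $Y$, \eqref{eq:rad} shows that $T_YZ_+$ is bounded from $\vB$ to $L^2_{-1/2}$. By duality,
\[
\|Z_-T_Yh\|_{\vB^*}\le C\|h\|_{1/2}\quad\text{for }h\in L^2_1 .
\]
Let $u\in\vU$ satisfy \eqref{eq:U}, and choose $h_j^\nu\in L^2_1$ converging to $h_j$ in $L^2_{1/2}$. Then the functions $Z_-\big(f+\sum_jT_{Y_j}h_j^\nu\big)$ converge in $\vB^*$ to some $w$. The class of $w$ lies in $\vK_-$, and $Lw=(1-P)Lu=Lu$. Thus $\phi=u-w\in\vE_E$ and $\phi^+=u^+$. The classes of $\vU$ are dense in $\vK$, so $\vK^+=\vK_+$. In the same way $\vK^-=\vK_-$.

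By \eqref{eq:balance} with $f=0$, the parts $\phi^-$ and $\phi^+$ have the same flux. This proves (2). Statement (3) now follows from Step III of Section \ref{sec:waves} and the spectral theorem.

\Step{Step III} We prove (1) by a closed range argument, as in the one-body theory \cite[Chapter 14]{Ho}. Let $\mathcal F:\vB\to\vK^+$ send $f$ to the class of $R_+f$, and give $\vK^+$ the flux inner product. Here $P=0$. By \eqref{eq:pair}, $\mathcal F^*\phi^+=-\i\phi$ for $\phi\in\vE_E$. By \eqref{eq:equiv}, $\mathcal F^*$ is bounded below on all of $\vK^+$. Hence $\mathcal F$ is onto.

Given $\phi\in\vE_E$, choose $f\in\vB$ with $\mathcal Ff=\phi^+$. Then $\phi-(R_+-R_-)f$ belongs to $\vE_E$ and has no outgoing part. It vanishes by \eqref{eq:equiv}, and so $\phi=\delta(H-E)(2\pi\i f)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:time}]
We take the upper sign and real $\eta$ and $g$. Note that $\psi\in\vB$, since $\varphi(H)=\vO(0)$. Put $O_R=R^{-1}\eta_R\,g\,\hat x\cdot p$. For $\epsilon>0$ Plancherel's formula gives
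\[
\int_0^\infty\e^{-2\epsilon t}\inp{O_R}_{\psi_t}\,\d t=\frac1{2\pi}\int\inp{O_R}_{R(E+\i\epsilon)\psi}\,\d E .
\]
Let $I$ be a compact neighbourhood of ${\rm supp}\,\varphi$ that contains no thresholds or eigenvalues. For $E\notin I$ we have $\|R(E+\i\epsilon)\psi\|_{H^1}\le C\inp{E}^{-1}$, so these energies contribute $O(R^{-1})$. On $I$ the integrand is bounded uniformly in $\epsilon$ and $R$, by Lemma \ref{lem:lap}(1).

The same bounds, with monotone convergence, show that $\psi_t$ and $p\psi_t$ are square integrable in $t$ on bounded sets. We may therefore let $\epsilon\to0$, and then $R\to\infty$, by dominated convergence. For $E\in I$ the class of $u=R(E+\i0)\psi$ is the outgoing part of $2\pi\i\,\delta(H-E)\psi$. Hence
\[
\inp{O_R}_u\to\inp{u,gDu}_\as=\sum_{k>0}k\int g\,\d\mu_k^E .
\]
Taking real parts finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:runge}]
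By the Hahn--Banach theorem it suffices to show that $\inp{f,\phi}=0$ for every $f\in L^2$ of bounded support with $\delta(H-E)f=0$. For such $f$, the class of $u=R_+f=R_-f$ lies in $\vK_+\cap\vK_-$, so $u\in\vB_0^*$.

We apply Lemma \ref{lem:lap}(3). If there are no thresholds above $E$, then $u$ has bounded support. Otherwise $\e^{\alpha'|x|}u\in L^2$ for some $\alpha'>\alpha$, and the standard energy estimate on shells shows that $\nabla\phi$ obeys the same growth bound as $\phi$. In both cases
\[
\inp{f,\phi}=\lim_{R\to\infty}\inp{(H-E)u,\chi_R\phi}=\lim_{R\to\infty}\inp{u,[H,\chi_R]\phi}=0 .\qedhere
\]
\end{proof}

\appendix

\section{Adapted functions}\label{app}

The construction of $m_\kappa$ below is essentially that of Yafaev \cite{Ya1}. We include the details for completeness.

\begin{proof}[Proof of Lemma \ref{lem:adapted}]
(1) For $b\ne a_{\max}$ let $d_b=\dim\bX_b$. Let $\lambda_b$ be independent random variables with smooth densities supported in $[1+2\kappa^{d_b},1+3\kappa^{d_b}]$, and let $\Phi_b$ be their distribution functions. Put
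\[
m_\kappa(x)=\mathbb E\max_{b\ne a_{\max}}\lambda_b|x_b|=\int_0^\infty\Big(1-\prod_b\Phi_b(t/|x_b|)\Big)\,\d t .
\]
This function is convex and homogeneous of degree one, and $|x|\le m_\kappa\le(1+3\kappa)|x|$. The product vanishes for $t\le|x|$, because of the factor with $b=a_{\min}$. For $t>0$ each factor is smooth in $x$, being equal to one when $|x_b|\le t/2$. So $m_\kappa$ is smooth away from zero. From $|\nabla m_\kappa|\le1+3\kappa$ and $x\cdot\nabla m_\kappa=m_\kappa\geq|x|$ we get $|\nabla m_\kappa-\hat x|^2\le(1+3\kappa)^2-1\le9\kappa$.

Let $y\in\bX_a\cap\bS$ and $\bX_b\not\subset\bX_a$. We claim that $b$ never attains the maximum at $y$. If it did, then $\lambda_b|y_b|\geq1$, and so $|y^b|^2\le6\kappa^{d_b}$. Let $\bX_c=\bX_a\cap\bX_b$, so that $d_c<d_b$. On $\bX_a$ the seminorm $|y^b|$ vanishes exactly on $\bX_c$, whence $|y^c|\le C|y^b|$. For small $\kappa$ this forces $c\ne a_{\max}$ and
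\[
\lambda_c|y_c|\geq(1+2\kappa^{d_b-1})(1-C\kappa^{d_b})>1+3\kappa^{d_b}\geq\lambda_b|y_b| ,
\]
which is a contradiction. The $\lambda_b$ range over a compact set, so the claim persists near $y$. There the maximum involves only planes $\bX_b\subset\bX_a$, and hence depends only on $x_a$. Thus $m_\kappa$ is adapted.

(2) Let $\theta\in\bS$ and let $\bX_a$ be the smallest plane containing $\theta$. Let $\Pi(x)$ be the orthogonal projection onto $\bX_a\cap x^\perp$. It depends only on $x_a$ and is smooth near $\theta$.

We have $|\theta_b|<1$ whenever $\bX_b\subsetneq\bX_a$. For $\kappa$ small, depending on $\theta$, the maximum in (1) is therefore attained at $a$ throughout a conic neighbourhood of $\theta$. There $m_\kappa=c|x_a|$ and $m_\kappa''=c\,\Pi/|x_a|$ with $c\geq1$. A tangential field takes values in the range of $\Pi$ near $\theta$, so $\sum_jY_j\otimes Y_j\le C|x|m_\kappa''$ near $\theta$. Cover $\bS$ by finitely many such neighbourhoods, and let $m$ be a large multiple of the sum of the corresponding convex functions.

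(3) With $\theta$, $a$ and $\Pi$ as in (2), we have $n''=\Pi n''\Pi$ near $\theta$, since $n=n(x_a)$ and $n''x=0$. Choose an adapted cutoff $g_\theta$ of degree zero with $g_\theta(\theta)\neq0$. We take its support so small that this identity holds on it and that it meets only planes containing $\bX_a$. For an orthonormal basis $(e_i)$ of $\bX$, the fields $Y_{\theta,i}=g_\theta\Pi e_i$ are then tangential, and
\[
g_\theta^2\,|x|n''=\sum_{i,j}|x|(e_i\cdot n''e_j)\,Y_{\theta,i}\otimes Y_{\theta,j}.
\]
Sum over finitely many $\theta$ such that $\sum g_\theta^2>0$ on $\bS$, and divide by this sum.
\end{proof}

\end{document}
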